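\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb CP}
\newcommand{\HP}{\mathbb HP}
\newcommand{\OP}{\mathbb OP}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Fillings of cosphere bundles of projective spaces]{Sullivan's relation and symplectic fillings of cosphere bundles of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

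\begin{abstract}
We show that every symplectically aspherical filling of the unit cotangent bundle of $\CP^m$ or $\HP^m$, $m\ge 2$, or of $\OP^2$, is simply connected and has the integral cohomology ring and the intersection form of the disc cotangent bundle. For $\CP^m$ with $m$ odd or $m=2$, the filling is diffeomorphic to the disc cotangent bundle. The main step is a bound on the rank of the intersection form, obtained from a finite dimensional version of Sullivan's relation between product and coproduct.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}\label{sec:intro}

This paper deals with the filling problem for cotangent bundles. Given a closed Riemannian manifold $M$ of dimension $n$, let $D^*M$ be its disc cotangent bundle and $S^*M$ its cosphere bundle, with the canonical contact structure. A \emph{filling} of $S^*M$ is a compact connected symplectic manifold $(W,\omega)$ with $\partial W=S^*M$, carrying near the boundary an outward Liouville vector field which induces this cooriented contact structure. The filling is \emph{aspherical} if $\omega$ vanishes on $\pi_2(W)$. Liouville and Stein fillings are aspherical. A basic question, discussed for instance in~\cite{GKZ}, is how much an aspherical filling can differ from $D^*M$.

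For surfaces this has been studied by McDuff~\cite{McD90}, Wendl~\cite{We}, Li--Mak--Yasui~\cite{LMY}, and Sivek--Van Horn-Morris~\cite{SV}. In higher dimensions, uniqueness up to diffeomorphism is known for tori~\cite{BGM,GKZ}, for certain products with a circle factor~\cite{GKZ}, and for odd dimensional spheres~\cite{BSZ}, following~\cite{KZ,KO}. These results descend from the degree method of Eliashberg--Floer--McDuff~\cite{McD91,OV,BGZ}. In all of these higher dimensional examples the Euler characteristic of $M$ is zero, and the \emph{intersection map}
$$
c:H^*(W,\partial W)\to H^*(W)
$$
turns out to vanish. If $\chi(M)\neq0$ then $c$ is nonzero already for $D^*M$. Its image is the part of the cohomology which the boundary does not see, and one needs a way to bound it without proving that it vanishes.

Our aim is to obtain such a bound for the projective spaces
$$
M=\CP^m,\quad M=\HP^m\qquad(m\ge2),\qquad M=\OP^2\qquad (m=2).
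$$
We put $a=2,4,8$ respectively, so that $n=am$ and $\chi(M)=m+1$.

\begin{theorem}\label{thm:main}
Let $M$ be one of these projective spaces and let $W$ be an aspherical filling of $S^*M$. Then $W$ is simply connected and
$$
H^*(W;\Z)=\Z[b]/(b^{m+1}),\qquad |b|=a,
$$
where $b$ restricts on $S^*M$ to the pullback of a generator of $H^a(M;\Z)$. A generator of $H_n(W;\Z)$ has the same self-intersection number $\pm(m+1)$ as the zero section of $D^*M$.
\end{theorem}

No assumption is made on $c_1(W)$ or on the topology of the pair $(W,\partial W)$. Asphericity cannot be dropped, since one can blow up $D^*M$. In the complex case we can say more.

\begin{theorem}\label{thm:CP}
Every aspherical filling $W$ of $S^*\CP^m$, $m\ge2$, is diffeomorphic to a disc bundle over $\CP^m$. If $m$ is odd or $m=2$, then $W$ is diffeomorphic to $D^*\CP^m$. For even $m\ge4$ the same holds provided that $p_{m/2}(W)$ is the same multiple of $b^m$ as for $D^*\CP^m$.
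\end{theorem}

We do not know whether the last proviso is needed, and we do not determine the homotopy type of $W$ for $\HP^m$ and $\OP^2$.

The closest earlier results known to us are those of Zhou~\cite{Z1}. Using twisted coefficients, they control the rational cohomology of fillings of $S^*M$ in cases where $\pi_2(M)\ne0$, under assumptions on $c_1(W)$ and on $H^2(W)$. That approach is relevant to $\CP^m$, but not to $\HP^m$ or $\OP^2$. Zhou's recent preprint~\cite{Z2} studies filling rigidity through Rabinowitz Floer homology. Our arguments are independent of it, and we have not compared the two in detail.

The idea of the proof comes from work of Cieliebak and Oancea~\cite{CO}. They identify the intersection map with a continuation map, and show that after dividing symplectic homology by its image the product $\mu$ and the secondary coproduct $\lambda$ satisfy Sullivan's relation
\begin{equation}\label{eq:Sullivan-intro}
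\lambda\mu=(1\otimes\mu)(\lambda\otimes1)+(\mu\otimes1)(1\otimes\lambda)
\end{equation}
up to a term involving the unit, together with an anti-symmetry relation. We use relations of this type in the opposite direction: we keep the image of $c$ and read them as equations which it has to satisfy.

This can be done without Floer homology. We cap off $W$ to a closed manifold $X$, and we replace the coproduct by integration $\lambda$ over the holomorphic spheres of least area in $X$. This operation obeys a version of~\eqref{eq:Sullivan-intro}. For classes $x,y,z$ coming from $H^*(W,\partial W)$, with $z$ of even degree, it follows that
\begin{equation}\label{eq:anti-intro}
\lambda(xy)\,\lambda(z)=\lambda(xz)\,\lambda(y).
\end{equation}
Thus a single class $z$ with $\lambda(\pt)\lambda(z)\ne0$ forces $c$ to have rank at most one. The remaining work is to construct such a class in an unknown filling. We do so using only curves which lie in the cap.

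The paper is organized as follows. In \S\ref{sec:cap} we construct $X$ and its space of lines. In \S\ref{sec:Sullivan} we prove Sullivan's relation and~\eqref{eq:anti-intro}. In \S\ref{sec:comparison} we show that $W$ is simply connected and construct the classes $b$ and $z$. Theorem~\ref{thm:main} is proved in \S\ref{sec:image} and Theorem~\ref{thm:CP} in \S\ref{sec:CP}. In \S\ref{sec:applications} we give applications to Lagrangian submanifolds, cobordisms, and symplectic hyperplane sections. Appendix~\ref{sec:Schubert} contains the Schubert calculus that we need.

\section{Capping off a filling}\label{sec:cap}

{\bf Conventions.} Homology and cohomology have integer coefficients unless stated otherwise. For a closed oriented manifold, $\pt$ denotes the Poincar\'e dual of a point, and we write $x\cdot y=\int xy$. Throughout, $M$ is one of the spaces of Theorem~\ref{thm:main} and $Y=S^*M$. Since $n\ge4$, the manifold $Y$ is simply connected.

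\subsection{The model}
The symplectic cut of $D^*M$ along the periodic geodesic flow is a homogeneous projective manifold $X_0$ of complex dimension $n$. The boundary collapses to a hyperplane section $D$, which is again rational homogeneous~\cite{Ak,Au}.
\begin{center}
\begin{tabular}{c|c|c}
$M$ & $X_0$ & $D$\\ \hline
$\CP^m$ & $\CP^m\times\CP^m$ & flag manifold $\{\sum p_iq_i=0\}$\\
$\HP^m$ & $\mathrm{Gr}(2,2m+2)$ & isotropic Grassmannian\\
$\OP^2$ & $E_6/P_1$ & $F_4/P_4$
\end{tabular}
\end{center}
Let $(\omega_0,J_0)$ be the homogeneous K\"ahler structure of $X_0$, normalized so that $h=[\omega_0]$ is Poincar\'e dual to $D$. Then $c_1(X_0)=\iota h$ with $2\iota=n+a$. Choosing a disc bundle $W_0\cong D^*M$ of smaller radius, we obtain
$$
X_0=W_0\cup_YC,
$$
where the \emph{cap} $C$ is a closed tubular neighbourhood of $D$. The manifold $D$ is simply connected, and its homology is free and is generated by Schubert varieties.

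\begin{lemma}\label{lem:restriction}
The restriction $H^*(X_0)\to H^*(M)$ is onto. Its kernel consists of the classes which are Poincar\'e dual to cycles in $D$.
\end{lemma}

\begin{proof}
We have $H^*(X_0,W_0)=H^*(C,Y)=H^{*-2}(D)$. These groups, and those of $M$, lie in even degrees. Now use the exact sequence of the pair $(X_0,W_0)$.
\end{proof}

\subsection{The capped filling}
Let $(W,\omega)$ be an aspherical filling of $Y$. After attaching a piece of the symplectization and rescaling $\omega$, we may assume that $W$ and $W_0$ agree near their boundaries. We form the closed symplectic manifold
$$
X=W\cup_YC.
$$
We denote its symplectic form by $\omega$ and the Poincar\'e dual of $D$ again by $h$. Note that $h|_W=0$, and that $\pi_1(X)=\pi_1(W)$ by van Kampen's theorem.

\begin{lemma}\label{lem:area}
The classes $[\omega]$ and $h$ agree on $\pi_2(X)$.
\end{lemma}

\begin{proof}
The universal cover $\widetilde X$ consists of $\widetilde W$ and of copies of $C$, glued along copies of $Y$. Since $H_1(Y)=0$, the group $\pi_2(X)=H_2(\widetilde X)$ is generated by $H_2(\widetilde W)=\pi_2(W)$ and by copies of $H_2(C)$. Both classes vanish on $\pi_2(W)$, and they agree on $C$.
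\end{proof}

\subsection{Lines}
Let $J$ be a compatible almost complex structure on $X$ which equals $J_0$ on $C$.

\begin{definition}
A \emph{line} is an unparametrized $J$-holomorphic sphere in $X$ on which $h$ takes the value $1$ and $c_1(X)$ takes the value $\iota$. We denote by $\cF$ the space of lines, by $\pi:\cU\to\cF$ the universal line, and by $\ev:\cU\to X$ the evaluation map.
\end{definition}

\begin{proposition}\label{prop:lines}
For generic such $J$ the following hold.

(i) $\cF$ is a closed oriented manifold of dimension $2(n+\iota-3)$, and $\pi$ is a smooth oriented $S^2$-bundle.

(ii) A line which contains two distinct points of $D$ lies in $D$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:area}, every nonconstant $J$-holomorphic sphere has positive integer area. Lines have area $1$, so they are simple and cannot bubble. Hence $\cF$ is compact~\cite[Theorem~5.3.1]{MS}.

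A line contained in $C$ is a holomorphic sphere in $X_0$. It is regular because $TX_0$ is globally generated~\cite[Lemma~3.3.1]{MS}. Every other line meets the interior of $W$, and all such lines are regular for a generic choice of $J$ there~\cite[Theorem~3.1.6 and Remark~3.2.3]{MS}. The reparametrization group acts freely and properly, which gives (i).

Near $D$ the structure $J$ is integrable and $D$ is a complex hypersurface. Since a line has intersection number $1$ with $D$, part (ii) follows from positivity of intersections.
\end{proof}

We fix such a $J$. The space $\cF$ may be disconnected, and its elements may represent several homology classes. All our constructions apply in particular to $(X_0,J_0)$, where $\cF$ is the usual variety of lines.

\section{Sullivan's relation for lines}\label{sec:Sullivan}

In this section the coefficients lie in any commutative ring.

The class $H=\ev^*h$ has degree $1$ on the fibres of $\pi$. By the Leray--Hirsch theorem, $H^*(\cU)$ is a free module with basis $1,H$ over its subring $H^*(\cF)$. We define $\sigma,\tau\in H^*(\cF)$ by
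$$
H^2=\sigma H-\tau .
$$
For $x\in H^*(X)$ we write
$$
\ev^*x=\lambda(x)H+x',\qquad \lambda(x),\,x'\in H^*(\cF).
$$
Thus $\lambda=\pi_*\ev^*$ is integration over the lines. It has degree $-2$, and
$$
\lambda(h)=1,\qquad\lambda(h^2)=\sigma.
$$
The substitution $H\mapsto\sigma-H$ preserves the quadratic relation, so it defines a ring involution of $H^*(\cU)$ which fixes $H^*(\cF)$. We call it \emph{conjugation}. Put $x_+=\ev^*x$ and let $x_-$ be its conjugate. Then
$$
x_\pm=\lambda(x)h_\pm+x',\qquad h_++h_-=\sigma.
$$
The ring maps $x\mapsto x_+$ and $x\mapsto x_-$ play the roles of $x\mapsto x\otimes1$ and $x\mapsto1\otimes x$ in~\eqref{eq:Sullivan-intro}.

\begin{proposition}[Sullivan's relation]\label{prop:Sullivan}
For all $x,y\in H^*(X)$ we have
\begin{equation}\label{eq:Sullivan}
\lambda(xy)=\lambda(x)\,y_-+x_+\,\lambda(y).
\end{equation}
\end{proposition}

\begin{proof}
The coefficient of $H$ in $(\lambda(x)H+x')(\lambda(y)H+y')$ is
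$$
\sigma\lambda(x)\lambda(y)+\lambda(x)y'+x'\lambda(y).
$$
Now substitute $\sigma=h_-+h_+$.
\end{proof}

\begin{lemma}\label{lem:products}
(i) If $hx=hy=0$, then $\lambda(xy)=-\sigma\lambda(x)\lambda(y)$.

(ii) If $x$ and $y$ have positive degree, then
$$
\lambda(\pt)\lambda(xy)=\lambda(\pt)\lambda(h^2)\lambda(x)\lambda(y).
$$
\end{lemma}

\begin{proof}
If $hx=0$, then~\eqref{eq:Sullivan} gives $0=\lambda(hx)=x_-+h_+\lambda(x)$. Together with the conjugate equation this reads
\begin{equation}\label{eq:primitive}
x_\pm=-h_\mp\lambda(x).
\end{equation}
Inserting~\eqref{eq:primitive} for $x$ and $y$ into~\eqref{eq:Sullivan} proves (i).

For (ii), note that~\eqref{eq:primitive} applies to the class $\pt$. As $x$ has positive degree, the product of $\pt$ and $x$ vanishes, and~\eqref{eq:Sullivan} gives
$$
0=\lambda(\pt)\,x_-+\pt_+\lambda(x)=\lambda(\pt)\bigl(x_--h_-\lambda(x)\bigr).
$$
Hence $\lambda(\pt)x_\pm=\lambda(\pt)h_\pm\lambda(x)$, and likewise for $y$. It remains to multiply~\eqref{eq:Sullivan} by $\lambda(\pt)$ and to use $h_++h_-=\lambda(h^2)$.
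\end{proof}

\begin{corollary}[Anti-symmetry]\label{cor:anti}
If $hx=hy=hz=0$ and $z$ has even degree, then $\lambda(xy)\lambda(z)=\lambda(xz)\lambda(y)$.
\end{corollary}

\begin{proof}
Both sides equal $-\sigma\lambda(x)\lambda(y)\lambda(z)$.
\end{proof}

\begin{remark}
The operation $\lambda$ is a divided difference: $x_+-x_-=(h_+-h_-)\lambda(x)$. Divided differences are the original example of a coproduct satisfying~\eqref{eq:Sullivan-intro}, see~\cite{JR}. Computations with primitive classes on the universal line, as in Lemma~\ref{lem:products}(i), are familiar in algebraic geometry~\cite{BD,Bea}. Spaces of lines in a capped filling appear in~\cite{McD91,GN,KO}.
\end{remark}

We shall use the numbers
$$
\la x_1,\dots,x_r\ra=\int_\cF\lambda(x_1)\cdots\lambda(x_r),
$$
which are the genus zero Gromov--Witten invariants summed over the classes of lines. We shall also use the \emph{sweep} $\sw(y)=\ev_*\pi^*\lambda(y)\in H^*(X)$. This operation has degree $2-n-a$ and satisfies
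$$
\sw(y)\cdot w=\la y,w\ra.
$$

\section{Classes determined by the cap}\label{sec:comparison}

\subsection{Comparison with the model}
For $\gamma\in H_*(D)$ we write $[\gamma]$ for its Poincar\'e dual, both in $X$ and in $X_0$.

\begin{lemma}\label{lem:comparison}
Let $\gamma,\gamma'\in H_*(D)$ satisfy $|\gamma|+|\gamma'|<2n-2$. Suppose that $x_i\in H^*(X)$ and $x_i^0\in H^*(X_0)$ have the same restriction to $D$, for $i=1,\dots,r$. Then
$$
\la[\gamma],[\gamma'],x_1,\dots,x_r\ra_X=\la[\gamma],[\gamma'],x^0_1,\dots,x^0_r\ra_{X_0}.
$$
\end{lemma}

\begin{proof}
By general position, $\gamma$ and $\gamma'$ are represented by cycles in disjoint compact codimension zero submanifolds $K,K'\subset D$. Duality lifts $[\gamma]$ to $H^*(X,X\setminus K)$. Let $\cF_K$ be the compact set of lines which meet $K$. Integration over the fibre then lifts $\lambda([\gamma])$ to $H^*(\cF,\cF\setminus\cF_K)$. Doing the same for $\gamma'$, we lift $\lambda([\gamma])\lambda([\gamma'])$ to
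$$
H^*\bigl(\cF,\cF\setminus(\cF_K\cap\cF_{K'})\bigr).
$$
By Proposition~\ref{prop:lines}(ii), the compact set $\cF_K\cap\cF_{K'}$ consists of lines in $D$. It is therefore contained in the open set $\cF^\circ$ of lines which lie in the interior of $C$.

By excision, the integral can be computed on $\cF^\circ$. It then depends only on the oriented manifold $\cF^\circ$, on its universal line with the evaluation map to $C$, on the cycles in $K$ and $K'$, and on the classes $x_i|_C$. Since $C$ deformation retracts onto $D$, all these data are the same for $X$ and for $X_0$.
\end{proof}

Let $z_0\in H^n(X_0)$ be Poincar\'e dual to $M$. The following facts about the model are verified in Appendix~\ref{sec:Schubert}.

\begin{proposition}\label{prop:model}
There is a class $b_0\in H^a(X_0)$ with the following properties.

(i) The ring $H^*(X_0)$ is generated by $h$ and $b_0$.

(ii) There are classes $\gamma_0\in H_{n-a+2}(D)$ and $\gamma_1\in H_{n-2a+2}(D)$ such that $\sw[\gamma_0]=1$ and $\sw[\gamma_1]=b_0$ in $X_0$.

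(iii) $\la\pt,z_0,b_0\ra=\pm1$.
\end{proposition}

By Lemma~\ref{lem:restriction} and (i), the class $\beta=b_0|_M$ generates the ring $H^*(M)=\Z[\beta]/(\beta^{m+1})$. We also write $\beta$ for its pullbacks to $W_0$ and to $Y$.

\subsection{The fundamental group}

\begin{proposition}\label{prop:pi1}
The filling $W$ is simply connected.
\end{proposition}

\begin{proof}
Since $n-a+2<2n-2$, Lemma~\ref{lem:comparison} gives $\la[\gamma_0],\pt\ra=1$ in $X$. By resolving Schubert varieties we write $\gamma_0$ as an integer combination of classes $f_*[B]$, where $f:B\to D$ is a map from a closed oriented manifold. Perturb each $f$ inside $C$ so that it becomes transverse to $\ev$. Then
$$
Z_f=\{(p,\xi,\xi')\in B\times\cU\times\cU : f(p)=\ev(\xi),\ \pi(\xi)=\pi(\xi')\}
$$
is a closed oriented manifold of dimension $2n$. The map $e_f:Z_f\to X$ given by $\ev(\xi')$ has degree $\la[f_*[B]],\pt\ra$.

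Since $C$ is simply connected, $f$ lifts to a map $\tilde f$ into the universal cover $\widetilde X$. The line through $\xi$ has a unique lift which sends $\xi$ to $\tilde f(p)$. Evaluating this lift at $\xi'$, we obtain a lift of $e_f$ to $\widetilde X$. So the degree of $e_f$ is zero if $\pi_1(X)$ is infinite, and is divisible by $|\pi_1(X)|$ otherwise. An integer combination of these degrees equals $1$, hence $\pi_1(W)=\pi_1(X)$ is trivial.
\end{proof}

\subsection{The classes $b$ and $z$}
Choose a homogeneous integer polynomial $\Phi$ with $z_0=\Phi(h,b_0)$. In the capped filling $X$ we define
$$
b=\sw[\gamma_1]\in H^a(X),\qquad z=\Phi(h,b)\in H^n(X).
$$

\begin{proposition}\label{prop:bz}
We have $b|_C=b_0|_C$, $z|_C=0$, and $\la\pt,z,b\ra=\pm1$.
\end{proposition}

\begin{proof}
The value of $b$ on a class $\delta\in H_a(D)$ is $\la[\gamma_1],[\delta]\ra$. We have $|\gamma_1|+|\delta|=n-a+2<2n-2$, so by Lemma~\ref{lem:comparison} this is also the value of $b_0$ on $\delta$. As $H_*(D)$ is free, $b$ and $b_0$ agree on $D$, and hence on $C$. It follows that $z|_C=z_0|_C$, which vanishes because $M$ is disjoint from $C$.

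Since $n\ge2a$, every monomial of $\Phi$ has at least two factors. Write $\Phi=\sum_j n_ju_jv_j$ with integers $n_j$ and monomials $u_j,v_j$ of positive degree. Lemma~\ref{lem:products}(ii) gives
$$
\la\pt,z,b\ra=\sum_jn_j\la\pt,h^2,u_j(h,b),v_j(h,b),b\ra,
$$
and the same formula holds in $X_0$ for $z_0$ and $b_0$. The classes $\pt$ and $h^2$ are dual to cycles in $D$ of dimensions $0$ and $2n-4$. Lemma~\ref{lem:comparison} therefore shows that the two sums agree term by term. We conclude by Proposition~\ref{prop:model}(iii).
\end{proof}

\section{The image of the intersection map}\label{sec:image}

\begin{proposition}\label{prop:rank}
For every field $k$, the image of
$$
c:H^*(W,Y;k)\to H^*(W;k)
$$
is spanned by $z|_W$.
\end{proposition}

\begin{proof}
We use coefficients in $k$. Let $P\subset H^*(X)$ be the kernel of the restriction to $C$. It is the image of $H^*(X,C)=H^*(W,Y)$, so the image of $c$ is $P|_W$. By Lefschetz duality on $W$, a class $x\in P$ restricts to zero on $W$ if and only if $x\cdot y=0$ for all $y\in P$.

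Since $h$ is dual to $D$, we have $hP=0$. Put $\varphi(y)=\la\pt,y,b\ra$. By Proposition~\ref{prop:bz} we have $z\in P$ and $\varphi(z)=\pm1$.

Let $x,y\in P$ with $|x|+|y|=2n$, so that $xy=(x\cdot y)\,\pt$. We multiply the identity of Corollary~\ref{cor:anti} by $\lambda(b)$ and integrate over $\cF$. This yields
\begin{equation}\label{eq:key}
(x\cdot y)\,\varphi(z)=\la xz,y,b\ra.
\end{equation}
If $|x|>n$, then $xz=0$ and hence $x\cdot y=0$. Exchanging $x$ and $y$, we get the same conclusion for $|x|<n$. Thus $P|_W$ is concentrated in degree $n$.

If $|x|=|y|=n$, then $xz=(x\cdot z)\,\pt$ and~\eqref{eq:key} becomes
$$
(x\cdot y)\varphi(z)=(x\cdot z)\varphi(y).
$$
The pairing is symmetric because $n$ is even. Exchanging $x$ and $y$ therefore gives $(x\cdot y)\varphi(z)=\varphi(x)\,(z\cdot y)$. So the class $\varphi(z)x-\varphi(x)z$ pairs trivially with $P$, and it restricts to zero on $W$.
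\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Simple connectivity is Proposition~\ref{prop:pi1}. We write $b$ also for $b|_W$. By Proposition~\ref{prop:bz} we have $b|_Y=\beta$. Since $h|_W=0$, the class $z|_W=\Phi(0,b)$ is a multiple of $b^m$.

Let $k$ be a field. For a compact oriented manifold, the image of its cohomology in that of the boundary has half the dimension of the latter. The image of $H^*(W_0;k)$ in $H^*(Y;k)$ is spanned by $1,\beta,\dots,\beta^m$. The image of $H^*(W;k)$ contains these classes and has the same dimension, so the two images coincide. The kernel of $H^*(W;k)\to H^*(Y;k)$ is the image of $c$, which lies in $k\,b^m$ by Proposition~\ref{prop:rank}. Therefore $H^*(W;k)$ is spanned by $1,b,\dots,b^m$.

If the characteristic of $k$ divides $m+1=\chi(M)$, then the Gysin sequence shows that $\beta^m\ne0$ in $H^*(Y;k)$. In this case the classes $1,b,\dots,b^m$ are all nonzero, and so $\chi(W)=m+1$. The Euler characteristic does not depend on the field, hence these classes form a basis for every $k$. It follows that $H^*(W;\Z)$ is torsion free and that each $b^j$ with $j\le m$ is a generator. This determines the ring.

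Let $e$ and $e_0$ be the self-intersection numbers of generators of $H_n(W)$ and $H_n(W_0)$. The group $H^n(Y)=\Z/(m+1)$ is generated by $\beta^m$. It is the cokernel of $c$ in degree $n$, because $H^{n+1}(W,Y)=H_{n-1}(W)=0$. Thus $|e|=m+1=|e_0|$. The class $\beta^m$ is the restriction of a generator of $H^n(W)$, so its self-linking number in $Y$ is $-1/e\in\Q/\Z$, up to a universal sign. The same holds for $W_0$, so $1/e\equiv1/e_0$ modulo $\Z$. Since $m+1\ge3$, we obtain $e=e_0$.
\end{proof}

\section{Complex projective spaces}\label{sec:CP}

In this section $M=\CP^m$ and $n=2m$. We orient $M$ by $\beta^m$ and denote by $\nu_0$ its normal bundle in $W_0$.

\begin{lemma}\label{lem:disc}
There is an embedding $f:M\to W$ with $f^*b=\beta$ such that $W$ is diffeomorphic to the disc bundle of its normal bundle $\nu$. The oriented bundles $\nu$ and $\nu_0$ have the same Euler number $e=\pm(m+1)$.
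\end{lemma}

\begin{proof}
By Theorem~\ref{thm:main}, $W$ has the homotopy type of a complex of dimension $2m$. The map $W\to\CP^\infty$ classifying $b$ can therefore be deformed into $\CP^m$. It is then a homology isomorphism between simply connected spaces, hence a homotopy equivalence.

Let $f$ be a homotopy inverse. Since $W$ is simply connected of dimension $2n\ge8$, the Whitney trick deforms $f$ to an embedding into the interior. The complement of an open tubular neighbourhood is simply connected, and so are its two boundary components. By excision and duality it is an h-cobordism, and hence a product~\cite{Mi}. The Euler number of $\nu$ is the self-intersection number computed in Theorem~\ref{thm:main}.
\end{proof}

\begin{lemma}\label{lem:stable}
The class $[\nu]-[\nu_0]\in\widetilde{KO}(M)$ is the pullback of an element of $e\cdot\widetilde{KO}(S^n)$ under the collapse map $M\to S^n$. If it vanishes, then $\nu\cong\nu_0$.
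\end{lemma}

\begin{proof}
Let $L\to W$ be the complex line bundle with $c_1(L)=b$, and put
$$
d=[TW]-(m+1)[L\oplus\overline L]+2\in\widetilde K(W).
$$
The analogous class on $W_0$ vanishes, because $TW_0|_M=TM\oplus\overline{TM}$. Hence the realification of $f^*d$ is $[\nu]-[\nu_0]$. Moreover $d|_Y=0$, since the data on $W$ and on $W_0$ agree along $Y$. So $d$ is pulled back from $W/Y$.

By Lemma~\ref{lem:disc}, the space $W/Y$ is the Thom space of $\nu$, and its $n$-skeleton is $S^n$. The map $M\to W/Y$ thus factors up to homotopy through a map $M\to S^n$, whose degree is the Euler number $e$. By Hopf's theorem this is the collapse map followed by a self-map of $S^n$ of degree $e$. This proves the first claim.

If $[\nu]=[\nu_0]$, then $\nu\oplus\R\cong\nu_0\oplus\R$ as oriented bundles, because $\dim M=n$. So $\nu$ and $\nu_0$ are the orthogonal complements of two unit sections of one bundle of rank $n+1$. The only obstruction to a homotopy between these sections lies in $H^n(M)=\Z$. As $n$ is even, twice this obstruction is, up to sign, the difference of the Euler classes, which is zero.
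\end{proof}

\begin{lemma}\label{lem:CP2}
If $m=2$, then $f^*p_1(W)=p_1(W_0)|_M$.
\end{lemma}

\begin{proof}
Consider the closed oriented $8$-manifold $Z=W\cup_Y(-W_0)$. The classes $b$ and $\beta$ glue to a class $b\in H^2(Z)$. The complex bundles $TW$ and $TW_0$ glue to a complex bundle $E$ of rank $4$, which is stably isomorphic to $TZ$ as a real bundle. Write $c_i=c_i(E)$.

The restriction $H^2(W)\to H^2(Y)$ is injective and $c_1(W_0)=0$. Hence $c_1(W)=0$, and $c_1=0$ since $H^1(Y)=0$. In particular $Z$ is spin. Extending the outward Liouville field from $Y$ to a section of $E$, we find $c_4[Z]=\chi(W)-\chi(W_0)=0$. So rationally $p_1(Z)=-2c_2$ and $p_2(Z)=c_2^2$.

We have $H_3(Y;\Q)=H_4(Y;\Q)=0$. Therefore $H_4(Z;\Q)$ has a basis consisting of $\Sigma=f_*[M]$ and of the zero section $\Sigma_0\subset W_0$. The intersection form is $\mathrm{diag}(e,-e)$ with $e=\pm3$. For $u,v\in H^4(Z;\Q)$ this gives
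$$
u\cdot v=\bigl(u(\Sigma)v(\Sigma)-u(\Sigma_0)v(\Sigma_0)\bigr)/e.
$$
Put $\kappa=c_2(\Sigma)$. The total Chern class of $W_0$ is $(1-\beta^2)^3$, so $c_2(\Sigma_0)=-3$. The signature theorem reads
$$
0=(7p_2-p_1^2)[Z]=3\,c_2\cdot c_2=3(\kappa^2-9)/e,
$$
hence $\kappa=\pm3$.

Twisting the Dirac operator of $Z$ by the line bundle with first Chern class $b$ changes its index by the integer
$$
\Bigl(\frac{b^4}{24}-\frac{p_1b^2}{48}\Bigr)[Z]=\frac{b^2\cdot b^2+c_2\cdot b^2}{24}=\frac{\kappa+3}{24e}.
$$
This rules out $\kappa=3$. Thus $\kappa=-3$, and the lemma follows from $p_1=-2c_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CP}]
The first assertion is Lemma~\ref{lem:disc}. By Lemma~\ref{lem:stable}, for the others it suffices to show that $[\nu]=[\nu_0]$.

If $m$ is odd, then $e$ is even and $\widetilde{KO}(S^{2m})$ is $0$ or $\Z/2$. So the difference vanishes.

If $m$ is even, then $\widetilde{KO}(S^{2m})=\Z$ is detected by $p_{m/2}$. The difference $[\nu]-[\nu_0]$ comes from the sphere and has no lower Pontryagin classes. Its class $p_{m/2}$ therefore equals $f^*p_{m/2}(W)-p_{m/2}(W_0)|_M$. This is zero by Lemma~\ref{lem:CP2} if $m=2$, and by hypothesis if $m\ge4$.
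\end{proof}

\section{Applications}\label{sec:applications}

We return to an arbitrary $M$ as in Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:Lag}
If $L$ is a closed orientable Lagrangian submanifold of an aspherical filling of $S^*M$, then $\chi(L)=r^2(m+1)$ for some integer $r$. In particular, there is no Liouville cobordism whose convex end is $S^*M$ and whose concave end is the link of an isolated hypersurface singularity with positive Milnor number.
\end{corollary}

\begin{proof}
The self-intersection number of an orientable Lagrangian is its Euler characteristic, up to a sign which depends only on $n$. If $[L]$ is $r$ times a generator of $H_n(W)$, then Theorem~\ref{thm:main} gives $\chi(L)=r^2\chi(M)$. Gluing a cobordism as in the statement to the Milnor fibre would produce a Liouville filling of $S^*M$ which contains a Lagrangian sphere. This is impossible, because $n$ is even and $m+1\ge3$.
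\end{proof}

The next statement is a symplectic Lefschetz hyperplane theorem for the manifolds $D$ of \S\ref{sec:cap}.

\begin{corollary}\label{cor:Lefschetz}
Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n$. Suppose that it contains $(D,\omega_0|_D)$ as a symplectic submanifold which is Poincar\'e dual to $[\omega]$. Then the pair $(X,D)$ is $(n-1)$-connected, and $X$ has the same integral homology groups as $X_0$.
\end{corollary}

\begin{proof}
Since $H^2(D)$ is torsion free, the normal bundle of $D$ has first Chern class $h|_D$. By the symplectic neighbourhood theorem, $D$ has a neighbourhood symplectomorphic to a sufficiently thin cap $C$. The closure $W$ of its complement is a filling of $S^*M$ on which $\omega$ is exact. By Theorem~\ref{thm:main}, $X$ is simply connected and
$$
H_j(X,D)\cong H^{2n-j}(W)\cong H_j(X_0,D).
$$
These groups are free and lie in even degrees $j\ge n$. The claims follow from the relative Hurewicz theorem and the exact sequence of the pair.
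\end{proof}

\appendix

\section{Schubert calculus in the model}\label{sec:Schubert}

Here we prove Proposition~\ref{prop:model}. Let $*$ denote the small quantum product of $X_0$, with the same variable $q$ for all classes of lines. The coefficient of $q$ in $x*y$ pairs with $w$ to $\la x,y,w\ra$. In particular, the coefficient of $q$ in $h*y$ is $\sw(y)$.

Lemma~\ref{lem:restriction} has two consequences which we use in each case. First, multiples of $h$ and classes of degree $>n$ are dual to cycles in $D$. Second, $z_0$ is indivisible. Since $hz_0=0$, the class $z_0$ generates the kernel of $h$ on $H^n(X_0)$ whenever this kernel has rank one.

\subsection*{The case $X_0=\CP^m\times\CP^m$}
The cohomology ring is generated by the two hyperplane classes $s$ and $t$, with $h=s+t$. We take $b_0=t$. The quantum relations are $s^{m+1}=t^{m+1}=q$. As $m\ge2$, they give
$$
\sw(hs^{m-1})=1,\qquad\sw(s^mt)=t.
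$$
We have $z_0=\pm\sum_{i=0}^m(-1)^is^it^{m-i}$. So the coefficient of $q$ in $t*z_0$ is $\pm1$, which proves (iii).

\medskip

In the other two cases $X_0$ is minuscule. For such a manifold, quantum multiplication by $\pt$ sends every Schubert class to a Schubert class times a power of $q$, see~\cite{CMP2}. We shall choose a Schubert class for $b_0$. For degree reasons we then have $\pt*b_0=q\,s$ with $s\in H^n(X_0)$ a Schubert class, so that
$$
\la\pt,z_0,b_0\ra=s\cdot z_0.
$$
Poincar\'e duality permutes the Schubert classes. Hence (iii) follows once we know that all coefficients of $z_0$ in the Schubert basis of $H^n(X_0)$ are $\pm1$.

\subsection*{The case $X_0=\mathrm{Gr}(2,2m+2)$}
Denote the Schubert classes by $s_{i,j}$, $2m\ge i\ge j\ge0$. The ring is generated by $h=s_{1,0}$ and $b_0=s_{2,0}$. The quantum Pieri rule~\cite{Ber} gives $\sw(s_{2m,j})=s_{j-1,0}$ for $j\ge1$. As $2m\ge4$, we obtain
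$$
\sw(s_{2m,1})=1,\qquad\sw(s_{2m,3})=b_0,
$$
and both arguments have degree $>n$. By the classical Pieri rule, the kernel of $h$ in degree $n$ is generated by $\sum_{j=0}^m(-1)^js_{2m-j,j}$.

\subsection*{The case $X_0=E_6/P_1$}
We use the Hasse diagram in~\cite{IM} and the quantum Chevalley formula~\cite{FW,CMP1}. There are two Schubert classes of complex codimension $4$, and their sum is $h^4$. The integral cohomology ring is generated by $h$ and one class of degree $8$ by~\cite{TW}, so either of these two classes can serve as the second generator.

In each complex codimension $11,\dots,16$, exactly one Schubert class has nonzero sweep. This sweep is a Schubert class, of codimension $0,\dots,5$ respectively. Codimension $11$ provides $\gamma_0$. Codimension $15$ provides $\gamma_1$, and we let $b_0$ be its sweep.

Finally, there are three Schubert classes $s_8,s_8',s_8''$ of codimension $8$ and two classes $s_9',s_9''$ of codimension $9$. With suitable labels they satisfy
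$$
hs_8=s_9',\qquad hs_8'=s_9'+s_9'',\qquad hs_8''=s_9''.
$$
Hence $z_0=\pm(s_8-s_8'+s_8'')$, which completes the proof. \qed

\end{document}
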